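\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\scp}[2]{\langle #1 , #2 \rangle}
\newcommand{\proj}[1]{| #1 \rangle\langle #1 |}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\pP}{\psi_{\mathrm P}}
\newcommand{\fP}{\varphi_{\mathrm P}}
\newcommand{\eP}{e_{\mathrm P}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
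\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title{The Landau--Pekar equations: Higher-order corrections\\ and the limit of their accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the Fr\"ohlich dynamics at large coupling $\alpha$, starting from an electron bound by a
coherent phonon field. For every such field and suitably dressed initial states we construct
approximations of arbitrary order in $\alpha^{-1}$, valid in the energy norm for times of order
$\alpha^2$. For Pekar product states this gives the optimal rate $\alpha^{-2}$ for the phonon density
matrix. For fields within $O(\alpha^{-1})$ of the Pekar minimizer we prove a norm approximation up to
times of order $\alpha^3$, whereas earlier bounds end at $\alpha^2\log\alpha$. For these data the
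Landau--Pekar equations describe the reduced density matrices whenever $|t|\ll\alpha^3$. They fail at
times of order $\alpha^3$, when the polaron spreads like a free particle with the Landau--Pekar mass.
\end{abstract}

\section{Introduction}

An electron in a polar crystal can be bound by the polarization that surrounds it. In Fr\"ohlich's
model this polarization is a quantum field. When the coupling constant $\alpha$ is large, the field is
slow and nearly classical, and one is led to the equations of Landau and Pekar \cite{LP}. Leopold,
Rademacher, Schlein and Seiringer \cite{LRSS} proved that these equations approximate the Fr\"ohlich
dynamics in norm, with error $C\alpha^{-1}|t|^{1/2}$, if the electron starts in the ground state of the
potential created by a coherent field. Once quantum fluctuations are included, the best known bound is
$C\alpha^{-1}e^{C|t|/\alpha^2}$ \cite{M,LMRSS,FRS}. It carries no information after a multiple of
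$\alpha^2\log\alpha$, even for the product state built from the Pekar minimizer.

In this paper we improve both the precision and the range of times. For all fields considered in
\cite{LRSS} we obtain an expansion to every order in $\alpha^{-1}$, in the energy norm. Near the Pekar
minimizer we replace the exponentially growing error by $C(\alpha^{-1}+\alpha^{-3}|t|)$, and we also
determine the wave function at times of order $\alpha^3$. This is the time scale on which the
Landau--Pekar description ends. Indeed, a Pekar product state has momentum fluctuations of order
$\alpha$, while the polaron has mass of order $\alpha^4$. One therefore expects the position of the
polaron to be uncertain on the scale of its own size after a time $\alpha^3$. We prove this and compute
the resulting distribution.

\section{Model and Results}

Let $\cF$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$ and number operator $N$. The
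creation and annihilation operators satisfy $[b(f),b^*(g)]=\scp{f}{g}$. We write
$\phi(f)=b(f)+b^*(f)$, $W(f)=e^{b^*(f)-b(f)}$ and $\cF^\infty=\bigcap_\ell\dom N^\ell$. Throughout,
\[
\alpha\geq1,\qquad \eps=\alpha^{-1},\qquad \tau=\alpha^{-2}t .
\]
In strong coupling units the Fr\"ohlich Hamiltonian on $L^2(\R^3)\otimes\cF$ is given by the quadratic
form
\begin{equation}
H_\alpha=-\Delta+\eps\,\phi(G_x)+\eps^2N,\qquad \widehat{G_x}(k)=|k|^{-1}e^{-ik\cdot x}.
\end{equation}
We describe the phonons in position space and use the unitary Fourier transform. The annihilation
operators of \cite{LRSS} are $\eps b$, so their $W(\alpha^2\varphi)$ is our $W(\alpha\varphi)$. The form
domain $\cQ$ of $H_\alpha$ and its dual $\cQ^*$ carry the norms
\begin{equation}
\norm{\Psi}_\pm=\big\|(1-\Delta+\eps^2N)^{\pm1/2}\Psi\big\| .
\end{equation}
We call $\norm{\cdot}_+$ the energy norm. The reduced density matrices of a state $\Psi$ are
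$\gamma^{\rm el}=\Tr_{\cF}\proj{\Psi}$ and the operator $\gamma^{\rm ph}$ defined by
$\scp{g}{\gamma^{\rm ph}g}=\eps^2\norm{b(g)\Psi}^2$.

The Landau--Pekar equations read
\begin{equation}\label{eq:LP}
i\partial_t\psi_t=h_{\varphi_t}\psi_t,\qquad i\alpha^2\partial_t\varphi_t=\varphi_t+\sigma_{\psi_t},
\end{equation}
where
\[
h_\varphi=-\Delta+V_\varphi,\qquad V_\varphi=2(2\pi)^{3/2}(-\Delta)^{-1/2}\Re\,\varphi,\qquad
\sigma_\psi=(2\pi)^{3/2}(-\Delta)^{-1/2}|\psi|^2 .
\]
Our hypothesis on the initial field is that of \cite{LRSS}.

\begin{assumption}\label{ass}
The field $\varphi_0\in L^2(\R^3)$ satisfies $e(\varphi_0):=\inf\mathrm{spec}\,h_{\varphi_0}<0$.
\end{assumption}

If $e(u)<0$, then $h_u$ has a unique positive normalized ground state $\psi_u$, with a spectral gap
$\Lambda(u)>0$ above it. We let $R_u$ be the inverse of $h_u-e(u)$ on $\{\psi_u\}^\perp$, extended by
$R_u\psi_u=0$. The Pekar functional $F(u)=e(u)+\norm{u}_2^2$ has a minimum $\eP<0$. By \cite{Lieb} it is
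attained exactly at the translates of a real radial function $\fP$. With $\pP=\psi_{\fP}$ one has
$\fP=-\sigma_{\pP}$.

In order to have coefficients that do not depend on $\alpha$, we expand around the adiabatic limit of
\eqref{eq:LP},
\begin{equation}\label{eq:slow}
i\partial_\tau u_\tau=u_\tau+\sigma_{\psi_{u_\tau}},\qquad u_0=\varphi_0 .
\end{equation}
We call $I=[-T,T]$ or $I=\R$ \emph{admissible} if $u_\tau$ exists on $I$ and
$\inf_{\tau\in I}\Lambda(u_\tau)>0$.

\begin{lemma}\label{lem:slow}
Under Assumption \ref{ass}, equation \eqref{eq:slow} has a unique maximal solution with $e(u_\tau)<0$.
It is bounded in $L^2$ and conserves $F$. Every interval $[-T,T]$ on which it exists is admissible. If
$F(\varphi_0)<0$, the solution is global. If $F(\varphi_0)-\eP$ is small enough, then $\R$ is admissible.
\end{lemma}

We define the Bogoliubov Hamiltonian and the unitary operator that follows the classical field by
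\begin{align}
\bH_u&=N-\scp{\psi_u}{\phi(G_x)R_u\phi(G_x)\psi_u}_{L^2(\R^3)},\label{eq:bog}\\
\cW_t&=e^{-i\alpha^2S(\tau)}W(\alpha u_\tau),\qquad
S(\tau)=\int_0^\tau d\tau'\,\big(e(u_{\tau'})-\Re\scp{u_{\tau'}}{\sigma_{\psi_{u_{\tau'}}}}\big).
\end{align}

\begin{theorem}\label{thm:exp}
Let $\varphi_0$ satisfy Assumption \ref{ass}, let $I$ be admissible and let $\Upsilon\in\cF^\infty$. Let
$\xi_j(\tau)$ be the $\alpha$-independent vectors given by the recursion
\eqref{eq:rec1}--\eqref{eq:rec2} below. In particular $\xi_0(\tau)=\psi_{u_\tau}\otimes\Upsilon_0(\tau)$,
where $i\partial_\tau\Upsilon_0=\bH_{u_\tau}\Upsilon_0$ and $\Upsilon_0(0)=\Upsilon$. Set
\[
\Psi^{(n)}_t=\cW_t\sum_{j=0}^n\alpha^{-j}\xi_j(\tau).
\]
For every $n\geq0$ there are constants $C$ and $\ell$, depending only on $n$, $\varphi_0$ and $I$, such
that
\begin{equation}\label{eq:exp}
\big\|e^{-iH_\alpha t}\Psi_0^{(n)}-\Psi_t^{(n)}\big\|_+\leq
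C\alpha^{-n-1}e^{C|t|/\alpha^2}\big\|(N+1)^\ell\Upsilon\big\|
\end{equation}
for all $\alpha\geq1$ and $t\in\alpha^2I$.
\end{theorem}

\begin{corollary}\label{cor:rate}
Let $\varphi_0$ and $I$ be as in Theorem \ref{thm:exp}, and let $(\psi_t,\varphi_t)$ solve \eqref{eq:LP}
with initial data $(\psi_{\varphi_0},\varphi_0)$. Let $\gamma_t^{\rm ph}$ be the phonon density matrix of
$e^{-iH_\alpha t}\psi_{\varphi_0}\otimes W(\alpha\varphi_0)\Omega$. Then, for $t\in\alpha^2I$,
\begin{equation}\label{eq:rate}
\norm{\varphi_t-u_\tau}_2+\big\|\gamma^{\rm ph}_t-\proj{\varphi_t}\big\|_\tr\leq
C\alpha^{-2}e^{C|t|/\alpha^2}.
\end{equation}
\end{corollary}

\begin{remark}
For $n=0$ the initial state is the product $\psi_{\varphi_0}\otimes W(\alpha\varphi_0)\Upsilon$, and
\eqref{eq:exp} gives the rate of \cite{LMRSS} in a stronger norm. For $n\geq1$ the initial state contains
correlations, the first being $\xi_1(0)=-R_{\varphi_0}\phi(G_x)\psi_{\varphi_0}\otimes\Upsilon$. We do not
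claim a norm approximation beyond order $\alpha^{-1}$ for exact products. Corollary \ref{cor:rate} does
concern exact products. The earlier bound on $\gamma^{\rm ph}_t$ is $C\alpha^{-1/4}$ and requires
$\varphi_0\in H^{1/4}$ \cite{LMRSS}. The power $\alpha^{-2}$ is optimal, see Remark \ref{rem:opt}.
\end{remark}

We turn to longer times. The total momentum $P=-i\nabla_x+P_f$, with $P_f=d\Gamma(-i\nabla)$, commutes
with $H_\alpha$. We set
\begin{equation}
m=\tfrac23\norm{\nabla\fP}_2^2,\qquad p=\phi(-i\nabla\fP),\qquad \bH_\perp=\bH_{\fP}-\frac{p^2}{2m}.
\end{equation}
Here $m\alpha^4$ is the Landau--Pekar mass. The three commuting operators $p_j$ are the momenta of the
translational zero modes, and $\bH_\perp$ describes the remaining modes. The free motion of the polaron as
a whole is given by
\begin{equation}
\cT_t=\exp\Big[-it\Big(\eP+\frac{P^2}{2m\alpha^4}\Big)\Big].
\end{equation}
We shall also need the operators
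\begin{equation}\label{eq:K}
B_u=2(2\pi)^{3/2}\psi_u(-\Delta)^{-1/2},\qquad K_u=B_u^*R_uB_u,\qquad K=K_{\fP}
\end{equation}
on $L^2(\R^3)$. On real functions, $1-K$ is the Hessian of $F$ at $\fP$. The range of $K^{1/2}$ is dense
by Lemma \ref{lem:K}.

\begin{theorem}\label{thm:long}
For $\Upsilon\in\cF$ let $\Psi_t=e^{-iH_\alpha t}\,\pP\otimes W(\alpha\fP)\Upsilon$.
\begin{enumerate}
\item[(a)] Let $\Upsilon=\Omega$ or, more generally, $\Upsilon=W(f)\Omega$ with $f$ in the range of
$K^{1/2}$. There is a constant $C$, depending only on $f$, such that for all $t\in\R$ and $\alpha\geq1$
\begin{equation}\label{eq:longa}
\Big\|\Psi_t-\cT_t\Big(\pP\otimes W(\alpha\fP)e^{-it\alpha^{-2}\bH_\perp}\Upsilon\Big)\Big\|
\leq C\big(\alpha^{-1}+\alpha^{-3}|t|\big).
\end{equation}
\item[(b)] There is an $\alpha$-independent self-adjoint operator $\overline{\bH}_3$ on $\cF$, commuting
with $\bH_\perp$ and $p$, such that for every $\Upsilon\in\cF$ and every $T>0$
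\begin{equation}\label{eq:longb}
\lim_{\alpha\to\infty}\sup_{|t|\leq T\alpha^3}
\Big\|\Psi_t-\cT_t\Big(\pP\otimes W(\alpha\fP)e^{-it\alpha^{-2}\bH_\perp}
e^{-it\alpha^{-3}\overline{\bH}_3}\Upsilon\Big)\Big\|=0 .
\end{equation}
\end{enumerate}
\end{theorem}

The operator $\overline{\bH}_3$ is the part of the cubic operator \eqref{eq:H3} that preserves the
eigenspaces of $\bH_\perp$. It drops out of the reduced density matrices.

\begin{theorem}\label{thm:spread}
Let $\norm{\Upsilon}=1$, and let $\rho_\Upsilon$ be the probability distribution on $\R^3$ of the
observable $p/m$ in the state $\Upsilon$. As $\alpha\to\infty$, the electron density matrix of the state
$\Psi_t$ from Theorem \ref{thm:long} satisfies
\begin{equation}\label{eq:el}
\gamma^{\rm el}_{s\alpha^3}\longrightarrow\int\rho_\Upsilon(dv)\,\proj{\pP(\cdot-sv)}
\end{equation}
in trace norm, uniformly for $s$ in bounded sets. If $\Upsilon\in\dom N^{1/2}$, then in the same sense
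\begin{equation}\label{eq:ph}
\gamma^{\rm ph}_{s\alpha^3}\longrightarrow\int\rho_\Upsilon(dv)\,\proj{\fP(\cdot-sv)} .
\end{equation}
\end{theorem}

For product states of the type studied in \cite{LRSS} this has the following consequence.

\begin{corollary}\label{cor:sharp}
Fix $f\in L^2(\R^3)$ and let $\varphi_0=\fP+\alpha^{-1}f$ with $\alpha$ large. Let $(\psi_t,\varphi_t)$
solve \eqref{eq:LP} with initial data $(\psi_{\varphi_0},\varphi_0)$, and let $\gamma_t^{\rm el}$,
$\gamma_t^{\rm ph}$ belong to $e^{-iH_\alpha t}\psi_{\varphi_0}\otimes W(\alpha\varphi_0)\Omega$.
\begin{enumerate}
\item[(a)] If $\alpha\to\infty$ and $t/\alpha^3\to0$, then
$\|\gamma_t^{\rm el}-\proj{\psi_t}\|_\tr+\|\gamma_t^{\rm ph}-\proj{\varphi_t}\|_\tr\to0$.
\item[(b)] If $t=s\alpha^3$ with fixed $s\neq0$, then \eqref{eq:el} and \eqref{eq:ph} hold with the
measure
\[
(m/\pi)^{3/2}e^{-m|v-v_0|^2}dv,\qquad v_0=-\tfrac2m\scp{\nabla\fP}{\Im f}.
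\]
In particular, both density matrices stay at a positive distance from all operators of rank one.
\end{enumerate}
\end{corollary}

\begin{remark}
We obtain no rate in \eqref{eq:longb}. For fields at a fixed positive distance from the Pekar minimizers,
our results do not go beyond times of order $\alpha^2\log\alpha$.
\end{remark}

The rigorous study of this dynamics began with \cite{FS,FG}, where general Pekar products are treated for
times up to $o(\alpha)$. Griesemer \cite{G} noticed that the electronic gap allows one to reach
$|t|\ll\alpha^2$ for the Pekar minimizer, and \cite{LRSS} achieved the same under Assumption \ref{ass}.
The dynamics generated by \eqref{eq:bog} was derived by Mitrouskas \cite{M} for the minimizer and in
\cite{LMRSS} in general. Persistence of the gap at low energy is due to \cite{FRS}.

The recursion behind Theorem \ref{thm:exp} is modeled on Hagedorn's time-dependent Born--Oppenheimer
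expansion \cite{H}. Brooks and Mitrouskas \cite{BM} gave a stationary expansion for the confined polaron,
and \cite{AMZ} treats higher orders for coherent states of self-interacting fields. Separating the
translations from the internal modes is the collective coordinate idea of the physics literature
\cite{Gross}; see \cite{Stuart} for rigorous dynamical results on a one-dimensional kink. The mass $m$
and the operator $\bH_\perp$ appear in the work on the energy-momentum relation and the effective mass
\cite{MMS,BS,B}, and we use the description of the Hessian given in \cite{MMS}.

Our long-time argument needs no change of coordinates. We subtract the conserved quantity
$P^2/(2m\alpha^4)$ from $H_\alpha$. For the resulting evolution the zero modes are frozen at leading order,
so the approximation can be restarted after each time step of length $\alpha^2$ with the same constant. At
times of order $\alpha^3$ we combine the subtraction with the classical method of averaging.

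\section{Preliminaries}

Constants denoted by $C$ never depend on $\alpha$ or on time. We first list the known estimates that we
use. By \cite[Lemmas 3.2, A.2 and A.3]{LRSS}, which go back to \cite{FS,FG}, there are $C,c_0>0$ with
\begin{gather}
\norm{V_u}_6\leq C\norm{u}_2,\qquad \norm{V_u\psi}_2\leq C\norm{u}_2\norm{\psi}_{H^1},\label{eq:V}\\
\norm{b(G_x)\Psi}\leq C\big\|(1-\Delta)^{1/2}N^{1/2}\Psi\big\|,\label{eq:G}\\
C^{-1}(1-\Delta+\eps^2N)\leq H_\alpha+c_0\leq C(1-\Delta+\eps^2N).\label{eq:form}
\end{gather}
Since $\scp{\psi}{V_u\psi}=2\Re\scp{\sigma_\psi}{u}$, the bound \eqref{eq:V} also gives
\begin{equation}\label{eq:sigma}
\norm{\sigma_\psi-\sigma_\chi}_2\leq C(\norm{\psi}_{H^1}+\norm{\chi}_{H^1})\norm{\psi-\chi}_2 .
\end{equation}
By \cite[Lemma 2.1]{FG}, solutions of \eqref{eq:LP} are global and bounded in $H^1\times L^2$, uniformly in
$\alpha$ and $t$. They conserve $\norm{\psi_t}_2$ and the energy
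$\mathcal E(\psi,\varphi)=\scp{\psi}{h_\varphi\psi}+\norm{\varphi}_2^2$. The adiabatic theorem
\cite[Theorem 2.1]{LRSS} states that, if $\psi_0=\psi_{\varphi_0}$ and $\Lambda(\varphi_t)>\Lambda>0$ for
$|t|\leq t_0$, then
\begin{equation}\label{eq:adiab}
\min_{\theta\in\R}\big\|\psi_t-e^{i\theta}\psi_{\varphi_t}\big\|_2\leq C_\Lambda\eps^2(1+|\tau|)
\qquad\text{for }|t|\leq t_0 .
\end{equation}

By \eqref{eq:form}, $e^{-iH_\alpha t}$ is bounded on $\cQ$ and $\cQ^*$, uniformly in $t$ and $\alpha$. The
operator $W(\alpha u)$ is bounded on both spaces by $C(1+\norm{u}_2)$, because
$W(\alpha u)^*\eps^2NW(\alpha u)\leq2\eps^2N+2\norm{u}_2^2$. The operator $\cT_t$ is an isometry of both.

Let $\cX^\pm$ be the Fr\'echet spaces defined by the norms $\|(1-\Delta)^{\pm1/2}(N+1)^\ell\xi\|$,
$\ell\geq0$. Then $\cX^+\subset\cQ$ and $\cX^-\subset\cQ^*$, uniformly in $\alpha$. By \eqref{eq:G} and its
adjoint, $\phi(G_x)$ maps $\cX^+$ continuously to $\cX^-$, at the cost of half a power of $N+1$. The next
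lemma shows that $R_u$ maps $\cX^-$ back to $\cX^+$. For this reason no ultraviolet cutoff will be needed.

\begin{lemma}\label{lem:smooth}
Regard $L^2(\R^3)$ as a real space, and put $\Lambda(u)=0$ if $e(u)=0$. The functions $e$ and $\Lambda$ are
Lipschitz on bounded sets. On $\{e(u)<0\}$ the maps sending $u$ to $e(u)$, to $\psi_u\in H^1$, to
$\sigma_{\psi_u}\in L^2$ and to $R_u\in\mathcal B(H^{-1},H^1)$ are smooth. Each of their derivatives is
bounded in terms of $\norm{u}_2$ and $\Lambda(u)^{-1}$.
\end{lemma}

\begin{proof}
For normalized $\psi$, \eqref{eq:V} and the H\"older and Sobolev inequalities give
\begin{equation}\label{eq:Vform}
|\scp{\psi}{V_u\psi}|\leq C\norm{u}_2\norm{\nabla\psi}_2^{1/2}.
\end{equation}
On bounded sets we thus have $\pm(h_u-h_{u'})\leq C\norm{u-u'}_2(h_u+C)$. Hence the two lowest min-max
values of $h_u$, which lie in $[-C,0]$, are Lipschitz.

On the circle of radius $\Lambda(u)/2$ around $e(u)$, the resolvent $(h_u-z)^{-1}:H^{-1}\to H^1$ is bounded
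in terms of $\norm{u}_2$ and $\Lambda(u)^{-1}$. The Neumann series for $(h_{u'}-z)^{-1}$ therefore converges
for $u'$ in a ball around $u$ whose radius is controlled by the same quantities. The claims follow from
the formulas
\[
\proj{\psi_{u'}}=\frac{-1}{2\pi i}\oint dz\,(h_{u'}-z)^{-1},\qquad
R_{u'}=\frac1{2\pi i}\oint dz\,\frac{(h_{u'}-z)^{-1}}{z-e(u')},
\]
since $\psi_{u'}$ is obtained by projecting $\psi_u$ and normalizing, and
$e(u')=\scp{\psi_{u'}}{h_{u'}\psi_{u'}}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slow}]
By Lemma \ref{lem:smooth}, \eqref{eq:slow} is an ordinary differential equation with a smooth vector
field on the open set $\{e(u)<0\}$. Along a solution,
$\partial_\tau F(u)=2\Re\scp{u+\sigma_{\psi_u}}{\partial_\tau u}=0$. From \eqref{eq:Vform} we get
$e(u)\geq-C\norm{u}_2^{4/3}$. Hence $\norm{u_\tau}_2$ is bounded, and so are $\norm{\psi_{u_\tau}}_{H^1}$
and $\norm{\partial_\tau u_\tau}_2$. Compact intervals are admissible because $\Lambda$ is continuous.

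Let $F(\varphi_0)<0$. At a finite endpoint of the interval of existence, $u_\tau$ would have a limit $u$
with $e(u)\leq F(\varphi_0)<0$, and the solution could be continued. The last claim follows from the
continuity and translation invariance of $\Lambda$, together with the bound
$F(u)-\eP\geq c\min_y\norm{u-\fP(\cdot-y)}_2^2$ of \cite[Lemma 2.7]{FRS}, where $c>0$.
\end{proof}

The following lemma converts a residual that is small in $\cQ^*$ into an error that is small in $\cQ$.

\begin{lemma}\label{lem:stab}
Let $t\mapsto\Xi_t$ be $C^1$ in $\cQ$, and assume that $r_t=(H_\alpha-i\partial_t)\Xi_t$ is $C^1$ in
$\cQ^*$. Then
\[
\big\|e^{-iH_\alpha t}\Xi_0-\Xi_t\big\|_+\leq C\norm{r_0}_-
+C\,\Big|\int_0^tdt'\,\big(\norm{r_{t'}}_-+\norm{\dot r_{t'}}_-\big)\Big| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:form}, $A=H_\alpha+c_0$ has a uniformly bounded inverse $\cQ^*\to\cQ$. In $\cQ^*$ we have
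\[
\frac d{dt}\Big[e^{iH_\alpha t}\big(\Xi_t-A^{-1}r_t\big)\Big]
=e^{iH_\alpha t}A^{-1}\big(ic_0r_t-\dot r_t\big).
\]
The right side is continuous in $\cQ$. We integrate, take the energy norm, and bound $\norm{r_t}_-$ by
$\norm{r_0}_-$ plus the integral of $\norm{\dot r}_-$.
\end{proof}

Finally, we recall the standard number estimate for quadratic generators; compare \cite{LMRSS,M}.

\begin{lemma}\label{lem:bog}
Let $\mathbb A_\tau$, $\tau\in I$, be symmetric operators on $\cF^\infty$ that change the particle number
by at most two. Assume that $\mathbb A_\tau(N+1)^{-1}$ is uniformly bounded and norm continuous. Then
$N-\mathbb A_\tau$ generates a unitary propagator $U(\tau,\tau')$, which is strongly continuous on
$\cF^\infty$ and satisfies
\[
\big\|(N+1)^\ell U(\tau,\tau')\Upsilon\big\|\leq e^{C_\ell|\tau-\tau'|}\big\|(N+1)^\ell\Upsilon\big\|.
\]
\end{lemma}

\begin{proof}
Replace $\mathbb A_\tau$ by the bounded operator $\mathbb A^M_\tau=1_{N\leq M}\mathbb A_\tau1_{N\leq M}$.
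Decomposing into sectors of fixed particle number gives
$|\scp{\Upsilon}{[(N+1)^{2\ell},\mathbb A_\tau^M]\Upsilon}|\leq C_\ell\|(N+1)^\ell\Upsilon\|^2$, uniformly
in $M$. By Gronwall's lemma the corresponding propagators $U_M$ obey the stated bound. Duhamel's formula
then gives $\norm{(U_M-U_{M'})\Upsilon}\leq CM^{-1}\|(N+1)^2\Upsilon\|$ for $M\leq M'$, on bounded time
intervals. By interpolation, $U_M\Upsilon$ converges in $\cF^\infty$, locally uniformly in time. The limit
solves the equation, and solutions are unique because the generator is symmetric.
\end{proof}

\section{Proof of the expansion}

\subsection{Proof of Theorem \ref{thm:exp}}

We suppress the variable $\tau$ and write $u=u_\tau$, $\sigma=\sigma_{\psi_u}$, $R=R_u$ and
\begin{equation}\label{eq:not}
L=h_u-e(u),\qquad \Phi=\phi(G_x-\sigma),\qquad \iota\Upsilon=\psi_u\otimes\Upsilon,\qquad
D=N-i\partial_\tau .
\end{equation}
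The maps $L,\Phi:\cX^+\to\cX^-$, $R:\cX^-\to\cX^+$, $\iota:\cF^\infty\to\cX^+$ and
$\iota^*:\cX^-\to\cF^\infty$ are continuous. By Lemmas \ref{lem:slow} and \ref{lem:smooth} they are smooth
in $\tau$, and each derivative is bounded uniformly on $I$. They satisfy
\begin{equation}\label{eq:alg}
L\iota=R\iota=0,\qquad LR=1-\iota\iota^*,\qquad \iota^*\Phi\iota=0,\qquad \iota^*D\iota=D .
\end{equation}
The last identity holds because $\psi_u$ is real and normalized. Moreover
$\bH_u=N-\iota^*\Phi R\Phi\iota$, and Lemma \ref{lem:bog} applies to this operator by \eqref{eq:G}.

The Weyl relations give $W(f_t)^*\,i\partial_tW(f_t)=\phi(i\dot f_t)-\Im\scp{f_t}{\dot f_t}$. Together with
\eqref{eq:slow} this leads to
\begin{equation}\label{eq:dW}
\cW_t^*\,i\dot{\cW}_t=F(\varphi_0)+\eps\phi(u+\sigma).
\end{equation}
Since $\cW_t^*H_\alpha\cW_t=h_u+\norm{u}_2^2+\eps\phi(G_x+u)+\eps^2N$, we obtain
\begin{equation}\label{eq:conj}
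(H_\alpha-i\partial_t)\,\cW_t\xi(\tau)=\cW_t\big(L+\eps\Phi+\eps^2D\big)\xi(\tau)
\end{equation}
for every smooth curve $\xi$ in $\cX^+$.

We set $\xi_{-1}=\xi_{-2}=0$ and define $\xi_j=\iota\Upsilon_j+\eta_j$ for $j\geq0$ by
\begin{align}
\eta_j&=-R\big(\Phi\xi_{j-1}+D\xi_{j-2}\big),\label{eq:rec1}\\
i\partial_\tau\Upsilon_j&=\bH_u\Upsilon_j+\iota^*D\eta_j-\iota^*\Phi R\big(\Phi\eta_j+D\xi_{j-1}\big),
\qquad \Upsilon_j(0)=\delta_{j0}\Upsilon .\label{eq:rec2}
\end{align}
Call a smooth curve in $\cX^\pm$ or $\cF^\infty$ \emph{controlled} if each defining norm of each of its
derivatives, including the zeroth, is at most $Ce^{C|\tau|}\|(N+1)^\ell\Upsilon\|$ for some $C,\ell$
independent of $\Upsilon$. Suppose that $\xi_{j-1}$ and $\xi_{j-2}$ are controlled in $\cX^+$. Then so is
$\eta_j$, and the source term in \eqref{eq:rec2} is controlled in $\cF^\infty$. Duhamel's formula and Lemma
\ref{lem:bog} bound $\Upsilon_j$, and its derivatives are bounded by differentiating \eqref{eq:rec2}. By
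induction, every $\xi_j$ is controlled in $\cX^+$.

We claim that
\begin{equation}\label{eq:order}
L\xi_j+\Phi\xi_{j-1}+D\xi_{j-2}=0\qquad\text{for all }j\geq0 .
\end{equation}
By \eqref{eq:rec1} and \eqref{eq:alg}, the left side is annihilated by $1-\iota\iota^*$. Applying $\iota^*$
to it gives $\iota^*\Phi\eta_{j-1}+\iota^*D\xi_{j-2}$. This vanishes for $j=0,1$, as $\eta_0=0$. At order
$j+2$ we insert \eqref{eq:rec1} and find
\[
\iota^*\Phi\eta_{j+1}+\iota^*D\xi_j
=(\bH_u-i\partial_\tau)\Upsilon_j+\iota^*D\eta_j-\iota^*\Phi R\big(\Phi\eta_j+D\xi_{j-1}\big),
\]
which is zero by \eqref{eq:rec2}. This proves \eqref{eq:order}.

By \eqref{eq:conj} and \eqref{eq:order}, the residual of $\Xi_t=\Psi_t^{(n+2)}$ is
\[
r_t=\eps^{n+3}\,\cW_t\big(\Phi\xi_{n+2}+D\xi_{n+1}+\eps D\xi_{n+2}\big).
\]
The bracket is controlled in $\cX^-$. With \eqref{eq:dW} it follows that
$\norm{r_t}_-+\norm{\dot r_t}_-\leq C\eps^{n+3}e^{C|\tau|}\|(N+1)^\ell\Upsilon\|$. Since
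$|t|=\eps^{-2}|\tau|$, Lemma \ref{lem:stab} bounds $\|e^{-iH_\alpha t}\Xi_0-\Xi_t\|_+$ by the right side of
\eqref{eq:exp}. The terms $j=n+1,n+2$ in $\Xi_0$ and $\Xi_t$ obey the same bound and can be removed. This
completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:rate}}

By Lemma \ref{lem:smooth} there is $\delta>0$ such that, on all balls of radius $\delta$ around the points
$u_\tau$, $\tau\in I$, the gap is uniformly positive and $u\mapsto\sigma_{\psi_u}$ is uniformly Lipschitz.
Consider the largest symmetric subinterval of $I$ on which $\norm{\varphi_t-u_\tau}_2\leq\delta$. There,
\eqref{eq:adiab} and \eqref{eq:sigma} give
\[
\norm{\partial_\tau(\varphi_t-u_\tau)}_2\leq C\norm{\varphi_t-u_\tau}_2+C\eps^2(1+|\tau|),
\]
and hence $\norm{\varphi_t-u_\tau}_2\leq C\eps^2e^{C|\tau|}$. Outside this subinterval the right side is at
least $\delta$. As $\varphi_t$ and $u_\tau$ are bounded, the estimate holds on all of $I$ with a larger $C$.

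Let $\xi=\cW_t^*e^{-iH_\alpha t}\psi_{\varphi_0}\otimes W(\alpha\varphi_0)\Omega$. Theorem \ref{thm:exp} with
$n=0$ yields
\begin{equation}\label{eq:xi}
\norm{\xi-\xi_0}\leq C\eps e^{C|\tau|},\qquad \|N^{1/2}\xi\|+\|N^{1/2}\xi_0\|\leq Ce^{C|\tau|}.
\end{equation}
The bound on $N^{1/2}\xi$ is where the energy norm is used. Define $\beta\in L^2$ by
$\scp{g}{\beta}=\scp{\xi}{b(g)\xi}$. Then
\[
\gamma_t^{\rm ph}=\proj{u_\tau}+\eps\big(|u_\tau\rangle\langle\beta|+|\beta\rangle\langle u_\tau|\big)
+\eps^2\gamma',\qquad \gamma'\geq0,\quad \Tr\gamma'=\|N^{1/2}\xi\|^2 .
\]
The vector $\Upsilon_0(\tau)$ contains only even numbers of phonons, so $\scp{\xi_0}{b(g)\xi_0}=0$. Thus
\[
\scp{g}{\beta}=\scp{\xi-\xi_0}{b(g)\xi}+\scp{b^*(g)\xi_0}{\xi-\xi_0},
\]
and \eqref{eq:xi} gives $\norm{\beta}_2\leq C\eps e^{C|\tau|}$. This proves \eqref{eq:rate}. \qed

\section{Accuracy up to times of order $\alpha^3$}

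\subsection{Preliminaries}

From now on the notation \eqref{eq:not} refers to the stationary solution $u_\tau=\fP$. We write
$W=W(\alpha\fP)$, so that $\cW_t=e^{-i\eP t}W$. By elliptic regularity, $\pP$ and $\fP$ belong to
$H^\infty=\bigcap_nH^n(\R^3)$. Since $\fP$ is real,
\begin{equation}\label{eq:WP}
W^*(H_\alpha-\eP)W=L+\eps\Phi+\eps^2N,\qquad W^*\eps PW=p+\eps P .
\end{equation}

We use the following facts from \cite[Lemma 1.1]{MMS}, which rest on the nondegeneracy theorem of Lenzmann
\cite{Len}: the operator $K$ is trace class, $0\leq K\leq1$, and the kernel of $1-K$ is spanned by the
three functions $\partial_j\fP$. (The normalization in \cite{MMS} differs from ours by a rescaling.) Lemma
\ref{lem:K} adds that $K$ is injective and has eigenfunctions in $H^\infty$. So there is an orthonormal
basis of real functions $w_j\in H^\infty$ with $Kw_j=\kappa_jw_j$ and
\[
1=\kappa_1=\kappa_2=\kappa_3>\kappa_4\geq\kappa_5\geq\dots>0,\qquad\sum_j\kappa_j<\infty,
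\]
where $w_j=(2/m)^{1/2}\partial_j\fP$ for $j\leq3$.

Let $b_j=b(w_j)$ and $\omega_j=\sqrt{1-\kappa_j}$. Expanding
$\phi(G_x)\iota=\frac12\sum_jB_{\fP}w_j\otimes(b_j+b_j^*)$ gives
\[
\bH_{\fP}=\sum_{j\geq1}\Big(b_j^*b_j-\frac{\kappa_j}4(b_j+b_j^*)^2\Big).
\]
For $j\leq3$ the summand equals $p_j^2/(2m)-\frac12$. The other summands are harmonic oscillators, and the
usual Bogoliubov diagonalization reads
\begin{equation}\label{eq:diag}
\bH_\perp=\frac12\sum_{j\geq1}(\omega_j-1)+\sum_{j\geq4}\omega_jd_j^*d_j,\qquad
d_j=\frac{(1+\omega_j)b_j-(1-\omega_j)b_j^*}{2\sqrt{\omega_j}} .
\end{equation}
We factorize $\cF=L^2(\R^3,dp)\otimes\cF_\perp$. The first factor is the Fock space of the modes $j\leq3$,
represented so that $p$ acts by multiplication. The operator $\bH_\perp$ acts on $\cF_\perp$ only.

\subsection{Proof of Theorem \ref{thm:long}(a)}

Let $\Theta(\tau,\theta)=e^{-i\theta p^2/2m}e^{-i\tau\bH_\perp}W(f)\Omega$. The following bounds hold
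uniformly in $\tau$.

\begin{lemma}\label{lem:mom}
Let $f$ be in the range of $K^{1/2}$. For every $\ell$,
\[
\sup_{\tau\in\R,\ |\theta|\leq1}\Big(\big\|(N+1)^\ell\Theta(\tau,\theta)\big\|
+\big\|P_f^2\,\Theta(\tau,\theta)\big\|\Big)<\infty .
\]
\end{lemma}

\begin{proof}
In the Heisenberg picture the two unitaries send $b_j$ to $\mu_jb_j+\nu_jb_j^*$, with
$|\mu_j|^2=1+|\nu_j|^2$ and
\begin{equation}\label{eq:nu}
\nu_j=\frac{i\theta}2\quad(j\leq3),\qquad
\nu_j=\frac{i\kappa_j}{2\omega_j}\sin(\omega_j\tau)\quad(j\geq4).
\end{equation}
Since $\omega_j\geq\omega_4>0$ for $j\geq4$, we have $|\nu_j|\leq C\kappa_j$ for all $j$. Put
$f_j=\scp{w_j}{f}$ and $a_j=\kappa_j^2+|f_j|^2$. By assumption $\sum_ja_j/\kappa_j<\infty$.

We write $\langle\cdot\rangle$ for expectations in $\Theta(\tau,\theta)$. This state is a product over the
modes, so the occupation numbers $n_j=b_j^*b_j$ are independent. With
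$\tilde b_j=\mu_j(b_j+f_j)+\nu_j(b_j^*+\overline{f_j})$ we have, for $\ell\geq1$,
\[
\langle n_j^\ell\rangle=\scp{\tilde b_j\Omega}{(\tilde b_j\tilde b_j^*)^{\ell-1}\tilde b_j\Omega}
\leq C_\ell\|\tilde b_j\Omega\|^2\leq C_\ell a_j,
\]
because $\tilde b_j\Omega$ contains at most one phonon and all coefficients are bounded. Writing
$N=n_j+(N-n_j)$ and using independence, we get
\begin{equation}\label{eq:nN}
\langle n_jN^\ell\rangle\leq C_\ell\,a_j\big(1+\langle N^\ell\rangle\big).
\end{equation}
Summation over $j$ and induction on $\ell$ bound all moments of $N$. On each sector of fixed particle
number, H\"older's inequality and Lemma \ref{lem:K} give
\[
|P_f|^4\leq N^3d\Gamma(\Delta^2)\leq CN^3\sum_j\kappa_j^{-1}n_j .
\]
By \eqref{eq:nN}, the expectation of the right side is at most $C\sum_ja_j/\kappa_j$.
\end{proof}

Since $P$ commutes with $H_\alpha$, the operators
\[
\mathcal U(\tau)=W^*\,\cT_t^*e^{-iH_\alpha t}\,W
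=e^{i\tau(p+\eps P)^2/2m}\;W^*e^{-i\alpha^2\tau(H_\alpha-\eP)}W
\]
form a unitary group. The left side of \eqref{eq:longa} equals
$\norm{\mathcal U(\tau)\iota\Theta(0,0)-\iota\Theta(\tau,0)}$. We shall show that
\begin{equation}\label{eq:step}
\norm{\mathcal U(\theta)\iota\Theta(\tau,0)-\iota\Theta(\tau+\theta,0)}\leq C\eps
\qquad\text{for all }\tau\in\R,\ |\theta|\leq1 .
\end{equation}
Dividing $[0,\tau]$ into at most $1+|\tau|$ steps then gives the bound $C\eps(1+|\tau|)$, which is
\eqref{eq:longa}.

We apply Theorem \ref{thm:exp} with $n=0$, $\varphi_0=\fP$, $I=[-1,1]$ and initial vector $\Theta(\tau,0)$.
By Lemma \ref{lem:mom} the error is uniform in $\tau$:
\begin{equation}\label{eq:step1}
\big\|W^*e^{-i\alpha^2\theta(H_\alpha-\eP)}W\iota\Theta(\tau,0)-\iota\Theta(\tau+\theta,\theta)\big\|
\leq C\eps .
\end{equation}
The operators $p_j$ and $[P_j,p_j]$ are bounded relative to $(N+1)^{1/2}$, and $N$ commutes with $P$. Hence
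$\dom N\cap\dom P^2\subset\dom\,(p+\eps P)^2$, and on this space
\[
\big\|\big((p+\eps P)^2-p^2\big)\xi\big\|\leq C\eps\,\big\|(1+N+P^2)\xi\big\| .
\]
Duhamel's formula, $\pP\in H^2$ and Lemma \ref{lem:mom} now give
\begin{multline*}
\big\|e^{i\theta(p+\eps P)^2/2m}\iota\Theta(\tau+\theta,\theta)-\iota\Theta(\tau+\theta,0)\big\|\\
\leq C\eps\sup_{|\theta'|\leq1}\big\|(1+N+P_f^2)\Theta(\tau+\theta,\theta')\big\|\leq C\eps .
\end{multline*}
Together with \eqref{eq:step1} this proves \eqref{eq:step}. \qed

\begin{remark}\label{rem:opt}
Take $\varphi_0=\fP$ and a fixed $\tau\neq0$ in Corollary \ref{cor:rate}, so that $\varphi_t=\fP$. Since
$w_1\perp\fP$, we have $\scp{w_1}{(\gamma_t^{\rm ph}-\proj{\fP})w_1}=\eps^2\norm{b_1\xi}^2$, with $\xi$ as in
\eqref{eq:xi}. By lower semicontinuity and \eqref{eq:nu} with $\theta=\tau$,
$\liminf_{\alpha\to\infty}\norm{b_1\xi}^2\geq\norm{b_1\xi_0}^2=\tau^2/4$. So the power $\alpha^{-2}$ in
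\eqref{eq:rate} cannot be improved.
\end{remark}

\subsection{Proof of Theorem \ref{thm:long}(b)}

We work with vectors that are smooth under translations. Let $\cS\subset\cF^\infty$ and
$\cS^\pm\subset\cX^\pm$ be the Fr\'echet spaces defined by the norms
\[
\big\|(1+N+P_f^2)^\ell\Upsilon\big\|\qquad\text{and}\qquad
\big\|(1-\Delta)^{\pm1/2}(1+N+P^2)^\ell\xi\big\|,\qquad\ell\geq0 .
\]
Conjugating one of $L,\Phi,R,\iota,\iota^*$ with the translation by $y$ produces the corresponding
operator for the field $\fP(\cdot-y)$. It depends smoothly on $y$ by Lemma \ref{lem:smooth}. Hence all
iterated commutators of these operators with the momentum have the same mapping properties as the operators
themselves. It follows that
\[
L,\Phi:\cS^+\to\cS^-,\qquad R:\cS^-\to\cS^+,\qquad \iota:\cS\to\cS^+,\qquad\iota^*:\cS^-\to\cS
\]
are continuous. For the same reason $b(g)$ and $b^*(g)$ act continuously on $\cS$ and $\cS^\pm$ if
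$g\in H^\infty$. In particular so does $p$, and $W$ preserves $\cS^\pm$ by \eqref{eq:WP}.

\subsubsection*{The cubic term}

By \eqref{eq:WP}, the map $\widetilde H=W^*(H_\alpha-\eP-\eps^4P^2/2m)W$ from $\cS^+$ to $\cS^-$ equals
\[
\widetilde H=L+\eps\Phi+\eps^2M_2+\eps^3M_3-\eps^4\frac{P^2}{2m},\qquad
M_2=N-\frac{p^2}{2m},\quad M_3=-\frac{p\cdot P+P\cdot p}{2m}.
\]
We define a continuous symmetric operator on $\cS$ by
\begin{equation}\label{eq:H3}
\bH_3=\iota^*\Phi R\Phi R\Phi\iota-\frac{p\cdot P_f+P_f\cdot p}{2m},
\end{equation}
and a map $J=\iota+\eps J_1+\eps^2J_2+\eps^3J_3$ from $\cS$ to $\cS^+$ by
\[
J_1=-R\Phi\iota,\qquad J_2=-R\Phi J_1,\qquad J_3=-R\big(\Phi J_2+M_2J_1+M_3\iota-J_1\bH_\perp\big).
\]

\begin{lemma}\label{lem:inter}
One has $\widetilde HJ=\eps^2J\bH_\perp+\eps^3\iota\bH_3+\eps^4\mathcal R_\eps$. Here $\mathcal R_\eps$ is a
polynomial in $\eps$ whose coefficients are continuous maps $\cS\to\cS^-$.
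\end{lemma}

\begin{proof}
We use \eqref{eq:alg}, $\iota^*J_1=0$, and the fact that $M_2$ acts on the Fock space only. The coefficients
of $\eps^0,\dots,\eps^3$ in $\widetilde HJ-\eps^2J\bH_\perp$ are
\begin{align*}
L\iota&=0,\\
LJ_1+\Phi\iota&=\iota\iota^*\Phi\iota=0,\\
LJ_2+\Phi J_1+M_2\iota-\iota\bH_\perp&=\iota\big(\iota^*\Phi J_1+M_2-\bH_\perp\big)=0,\\
LJ_3+\Phi J_2+M_2J_1+M_3\iota-J_1\bH_\perp&=\iota\iota^*\big(\Phi J_2+M_3\iota\big)=\iota\bH_3 .
\end{align*}
In the last step we used $\scp{\pP}{\nabla\pP}=0$.
\end{proof}

By \eqref{eq:diag}, $\bH_\perp$ has a complete set of eigenvectors. For an eigenvalue $\lambda$ let
$E_\lambda\subset\cF_\perp$ be the eigenspace, and let $\Pi_\lambda$ be the orthogonal projection onto
$L^2(\R^3,dp)\otimes E_\lambda$. We denote by $\mathscr S_\lambda$ the space of Schwartz functions of $p$
with values in $E_\lambda$. Lemma \ref{lem:eig} shows that $\dim E_\lambda<\infty$, and that the inclusion
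$\mathscr S_\lambda\subset\cS$ and the map $\Pi_\lambda:\cS\to\mathscr S_\lambda$ are continuous.

Conservation of momentum determines the structure of the diagonal blocks of $\bH_3$.

\begin{lemma}\label{lem:block}
On $\mathscr S_\lambda$, the operator $\Pi_\lambda\bH_3$ is multiplication by a smooth function
$C_\lambda(p)$ with values in the Hermitian operators on $E_\lambda$.
\end{lemma}

\begin{proof}
Let $g,g'\in\mathscr S_\lambda$. Both $\widetilde H$ and $p_j+\eps P_j$ are symmetric, and they commute by
\eqref{eq:WP}. Thus
\[
\scp{\widetilde HJg'}{(p_j+\eps P_j)Jg}=\scp{(p_j+\eps P_j)Jg'}{\widetilde HJg}.
\]
We insert $\widetilde HJg=\eps^2\lambda Jg+\eps^3\iota\bH_3g+O(\eps^4)$ from Lemma \ref{lem:inter}, and
likewise for $g'$. The terms containing $\lambda$ cancel exactly. Dividing by $\eps^3$ and letting
$\eps\to0$, we find $\scp{\bH_3g'}{p_jg}=\scp{p_jg'}{\bH_3g}$. So $\Pi_\lambda\bH_3$ commutes with $p_j$ on
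$\mathscr S_\lambda$.

If $g$ vanishes at a point $p^0$, then $g=\sum_j(p_j-p_j^0)g_j$ with $g_j\in\mathscr S_\lambda$, and hence
$\Pi_\lambda\bH_3g$ vanishes at $p^0$ as well. Therefore $(\Pi_\lambda\bH_3g)(p)=C_\lambda(p)g(p)$ for some
matrix $C_\lambda(p)$. Choosing $g$ constant on a ball shows that $C_\lambda$ is smooth. It is Hermitian
because $\bH_3$ is symmetric.
\end{proof}

We define $\overline{\bH}_3=\bigoplus_\lambda C_\lambda(p)$ on its maximal domain. This operator is
self-adjoint and commutes with $\bH_\perp$ and $p$. Let $\mathcal D$ be the linear span of the spaces
$C_c^\infty(\R^3;E_\lambda)$. It is dense in $\cF$.

\subsubsection*{Averaging}

\begin{lemma}\label{lem:av}
For $\Upsilon\in\mathcal D$ the convergence \eqref{eq:longb} holds in the energy norm.
\end{lemma}

\begin{proof}
By linearity we may take $\Upsilon\in C_c^\infty(\R^3;E_\lambda)$. Let $s=\eps^3t\in[-T,T]$. For a finite
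set $\Sigma$ of eigenvalues that contains $\lambda$ we put
\[
Y_s=e^{-isC_\lambda(p)}\Upsilon,\qquad
X_s=-\sum_{\lambda'\in\Sigma\setminus\{\lambda\}}\frac{\Pi_{\lambda'}\bH_3Y_s}{\lambda'-\lambda},\qquad
\Pi_\Sigma=\sum_{\lambda'\in\Sigma}\Pi_{\lambda'} .
\]
The function $Y_s(p)$ is smooth in $(s,p)$, and its support in $p$ is a fixed compact set. By Lemma
\ref{lem:eig}, $Y_s$ and $X_s$ are therefore smooth curves in $\cS$. They do not depend on $\alpha$, and
Lemma \ref{lem:block} gives
\begin{equation}\label{eq:homol}
(\bH_\perp-\lambda)Y_s=0,\qquad
(\bH_\perp-\lambda)X_s+(\bH_3-i\partial_s)Y_s=(1-\Pi_\Sigma)\bH_3Y_s .
\end{equation}

We apply Lemma \ref{lem:stab} to $\Xi_t=e^{-i\lambda\tau}\,\cT_tWJ(Y_s+\eps X_s)$. Its residual is
$r_t=e^{-i\lambda\tau}\,\cT_tW\tilde r_s$, where by Lemma \ref{lem:inter} and \eqref{eq:homol}
\[
\tilde r_s=\big(\widetilde H-\eps^2\lambda-i\eps^3\partial_s\big)J(Y_s+\eps X_s)
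=\eps^3\iota(1-\Pi_\Sigma)\bH_3Y_s+O(\eps^4).
\]
The remainder and its derivative in $s$ are $O(\eps^4)$ in every norm of $\cS^-$, uniformly for $|s|\leq T$,
with constants that depend on $\Sigma$. Moreover,
\[
\dot r_t=-ie^{-i\lambda\tau}\,\cT_tW\Big(\eP+\eps^2\lambda+\frac{\eps^2}{2m}(p+\eps P)^2
+i\eps^3\partial_s\Big)\tilde r_s .
\]
With $\delta_\Sigma=\sup_{|s|\leq T}\norm{(1-\Pi_\Sigma)\bH_3Y_s}$ we conclude that
\[
\norm{r_t}_-+\norm{\dot r_t}_-\leq C\eps^3\delta_\Sigma+C_\Sigma\,\eps^4,
\]
where $C$ does not depend on $\Sigma$. For $|t|\leq T\alpha^3$, the vector $\Xi_t$ differs in the energy norm
by at most $C_\Sigma\eps$ from $e^{-i\lambda\tau}\cT_tW\iota Y_s$, which is the approximation in
\eqref{eq:longb}. Lemma \ref{lem:stab} therefore yields
\[
\limsup_{\alpha\to\infty}\sup_{|t|\leq T\alpha^3}
\big\|\Psi_t-e^{-i\lambda\tau}\cT_tW\iota Y_s\big\|_+\leq CT\delta_\Sigma .
\]
As $\Sigma$ exhausts the eigenvalues, $\Pi_\Sigma\to1$ strongly. The set $\{\bH_3Y_s:|s|\leq T\}$ is compact
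in $\cF$, so $\delta_\Sigma\to0$.
\end{proof}

Both vectors in \eqref{eq:longb} depend linearly and isometrically on $\Upsilon$. Since $\mathcal D$ is
dense, Lemma \ref{lem:av} implies Theorem \ref{thm:long}(b). \qed

\subsection{Proof of Theorem \ref{thm:spread}}

The density matrices of two normalized states $\Psi,\Psi'$ satisfy
\begin{equation}\label{eq:cont}
\|\gamma^{\rm el}_\Psi-\gamma^{\rm el}_{\Psi'}\|_\tr\leq2\norm{\Psi-\Psi'},\qquad
\|\gamma^{\rm ph}_\Psi-\gamma^{\rm ph}_{\Psi'}\|_\tr\leq
\big(\norm{\Psi}_++\norm{\Psi'}_+\big)\norm{\Psi-\Psi'}_+ .
\end{equation}
We also have $\|e^{-iH_\alpha t}W\iota\Upsilon\|_+\leq C(\norm{\Upsilon}+\eps\|N^{1/2}\Upsilon\|)$, and
$\rho_\Upsilon$ depends continuously on $\Upsilon\in\cF$ in total variation. It is therefore enough to treat
normalized $\Upsilon\in\mathcal D$. To obtain uniformity, we consider sequences $\alpha\to\infty$ and
$s=t/\alpha^3\to s_0$.

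By Lemma \ref{lem:av} and \eqref{eq:cont} we may replace $\Psi_t$, after dropping a phase, by
\[
\Psi=e^{-icP^2}W\iota\Theta,\qquad c=\frac{s\eps}{2m},\qquad
\Theta=e^{-i\tau\bH_\perp}e^{-is\overline{\bH}_3}\Upsilon .
\]
Since $\bH_\perp$ and $\overline{\bH}_3$ commute with $p$, we have $\rho_\Theta=\rho_\Upsilon$. For $k\in\R^3$
let
\[
Q_k=W^*e^{ic((P+k)^2-P^2)}W=e^{ick^2}e^{isk\cdot(p+\eps P)/m}.
\]
For bounded $y$ and $s$, the vectors $e^{iy\cdot p}\Theta$ stay in a bounded subset of a finite sum of spaces
$\mathscr S_\lambda$, hence of $\cS$. By Duhamel's formula,
\[
\big\|\big(e^{iy\cdot(p+\eps P)}-e^{iy\cdot p}\big)\iota\Theta\big\|
\leq\eps\sup_{0\leq\theta\leq1}\big\|y\cdot P\,\iota e^{i\theta y\cdot p}\Theta\big\|\leq C\eps .
\]
For each fixed $k$ it follows that
\begin{equation}\label{eq:Q}
\big\|Q_k\iota\Theta-\iota e^{isk\cdot p/m}\Theta\big\|
+\big\|Q_k^*\iota\Theta-\iota e^{-isk\cdot p/m}\Theta\big\|\longrightarrow0 .
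\end{equation}

\paragraph{The electron.}
Let $\gamma$ be the right side of \eqref{eq:el} at $s_0$, and let $A=e^{ik\cdot x}e^{a\cdot\nabla_x}$ with
$k,a\in\R^3$. From $PA=A(P+k)$ and \eqref{eq:Q} we get
\[
\Tr(A\gamma^{\rm el}_\Psi)=\scp{\iota\Theta}{AQ_k\iota\Theta}\longrightarrow
\scp{\pP}{A\pP}\int\rho_\Upsilon(dv)\,e^{is_0k\cdot v}=\Tr(A\gamma).
\]
An operator with a Schwartz kernel is an integral of such $A$ against a Schwartz function of $(k,a)$. By
dominated convergence, $\gamma_\Psi^{\rm el}\to\gamma$ in the weak operator topology. All these operators are
positive and have trace one, so the convergence holds in trace norm. Indeed, every density matrix $\gamma'$
and every projection $\Pi$ satisfy $\|\gamma'-\Pi\gamma'\Pi\|_\tr\leq2(1-\Tr\Pi\gamma')^{1/2}$, and we can
choose $\Pi$ of finite rank with $\Tr\Pi\gamma$ close to one.

\paragraph{The phonons.}
Let $\hat b_k$ annihilate a phonon of momentum $k$. Since $\hat b_kP=(P+k)\hat b_k$,
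\[
\eps\hat b_k\Psi=e^{-icP^2}W\,Q_k^*\big(\widehat{\fP}(k)+\eps\hat b_k\big)\iota\Theta .
\]
We regard both sides as square integrable vector-valued functions of $k$. The contribution of
$\eps\hat b_k$ on the right has norm $\eps\|N^{1/2}\Theta\|\to0$. By \eqref{eq:Q} and dominated convergence,
\[
\int d^3k\,\Big\|W^*e^{icP^2}\eps\hat b_k\Psi-\widehat{\fP}(k)\,\iota e^{-isk\cdot p/m}\Theta\Big\|^2
\longrightarrow0 .
\]
In momentum space $\gamma_\Psi^{\rm ph}$ has the kernel $\scp{\eps\hat b_{k'}\Psi}{\eps\hat b_k\Psi}$. By the
Cauchy--Schwarz inequality for Hilbert--Schmidt operators, it differs by $o(1)$ in trace norm from the
operator with kernel
\[
\widehat{\fP}(k)\,\overline{\widehat{\fP}(k')}\int\rho_\Upsilon(dv)\,e^{-is(k-k')\cdot v}.
\]
This is the right side of \eqref{eq:ph}. \qed

\subsection{Proof of Corollary \ref{cor:sharp}}

By Lemma \ref{lem:smooth}, $\|\psi_{\varphi_0}-\pP\|_{H^1}\leq C\eps$. Up to a phase, the initial state is thus
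within $C\eps$ of $\pP\otimes W(\alpha\fP)W(f)\Omega$ in the energy norm. By \eqref{eq:cont}, Theorem
\ref{thm:spread} applies with $\Upsilon=W(f)\Omega$. In this coherent state the $p_j$ are independent
Gaussian variables with mean $-2\scp{\partial_j\fP}{\Im f}$ and variance $\|\partial_j\fP\|_2^2=m/2$. This
gives the stated measure. Distinct translates of a nonzero $L^2$ function are not proportional. So for
$s\neq0$ both limits have rank larger than one, which proves (b).

If $t/\alpha^3\to0$, the two limits are $\proj{\pP}$ and $\proj{\fP}$. It remains to show that the solution
of \eqref{eq:LP} has the same limits. Its energy is $F(\varphi_0)\leq\eP+C\eps^2$, because $F$ is smooth near
its minimizer. For normalized $\psi$,
\[
\mathcal E(\psi,\varphi)=\mathcal E(\psi,-\sigma_\psi)+\norm{\varphi+\sigma_\psi}_2^2
\geq\eP+\norm{\varphi+\sigma_\psi}_2^2 .
\]
Hence $\norm{\partial_t\varphi_t}_2\leq C\eps^3$, and $\norm{\varphi_t-\fP}_2\leq C(\eps+\eps^3|t|)\to0$. In
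particular $\psi_{\varphi_t}\to\pP$ and $\Lambda(\varphi_t)\to\Lambda(\fP)>0$. Finally,
\[
\Lambda(\varphi_t)\big(1-|\scp{\psi_t}{\psi_{\varphi_t}}|^2\big)
\leq\mathcal E(\psi_t,\varphi_t)-F(\varphi_t)\leq C\eps^2 .
\]
This proves (a). \qed

\appendix

\section{Auxiliary estimates}

\begin{lemma}\label{lem:K}
The operator $K$ is injective, its eigenfunctions belong to $H^\infty$, and $(1-\Delta)^2\leq CK^{-1}$ in
the sense of quadratic forms. The map $u\mapsto K_u$ is smooth on $\{e(u)<0\}$ with values in the
Hilbert--Schmidt class.
\end{lemma}

\begin{proof}
Write $B=B_{\fP}$. If $Kf=0$, then $Bf$ is a multiple of $\pP$. As $\pP>0$, the function
$(-\Delta)^{-1/2}f\in L^6$ is then constant, so $f=0$.

By \eqref{eq:V}, its adjoint and the Leibniz rule, $B$ and $B^*$ are bounded on $H^n$ for every integer
$n\geq0$. The potential $V_{\fP}$ is bounded together with all its derivatives, so $R$ maps $H^n$ to
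$H^{n+2}$. The same is then true of $K$. As the eigenvalues are nonzero, the eigenfunctions lie in
$H^\infty$.

Next we show that $\norm{Bf}_{H^{-1}}\leq C\norm{f}_{H^{-2}}$. For the part of $f$ with momenta $|k|\leq1$
this follows from \eqref{eq:V}. For the remaining part,
$\|(-\Delta)^{-1/2}f\|_{H^{-1}}\leq C\norm{f}_{H^{-2}}$, and multiplication by $\pP$ is bounded on $H^{-1}$.
Since $R:H^{-1}\to H^1$ is bounded, we get $K\leq C(1-\Delta)^{-2}$. Equivalently, $(1-\Delta)K^{1/2}$ is
bounded, which is the claimed inequality.

Finally,
\[
\big\|(1-\Delta)^{-1/2}B_u\big\|_{\rm HS}^2
=4\int d^3k'\,|\widehat{\psi_u}(k')|^2\int\frac{d^3k}{|k|^2(1+|k+k'|^2)}\leq C\norm{\psi_u}_2^2 .
\]
The operator $B_u$ is linear in $\psi_u$, and this estimate holds for any $L^2$ function in place of
$\psi_u$. The last claim thus follows from \eqref{eq:K} and Lemma \ref{lem:smooth}.
\end{proof}

\begin{lemma}\label{lem:eig}
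Every eigenspace $E_\lambda\subset\cF_\perp$ of $\bH_\perp$ is finite-dimensional. The space
$\mathscr S_\lambda$ is continuously embedded in $\cS$, and $\Pi_\lambda:\cS\to\mathscr S_\lambda$ is
continuous.
\end{lemma}

\begin{proof}
By \eqref{eq:diag}, a basis of eigenvectors is given by $d_{j_1}^*\cdots d_{j_n}^*\zeta_0$ with
$4\leq j_1\leq\dots\leq j_n$, where
\[
\zeta_0=\exp\Big(\frac12\sum_{j\geq4}z(\kappa_j)\,b_j^{*2}\Big)\Omega,\qquad
z(\kappa)=\frac{1-\sqrt{1-\kappa}}{1+\sqrt{1-\kappa}} .
\]
The excitation energy of such a vector is $\omega_{j_1}+\dots+\omega_{j_n}$. Suppose that infinitely many
tuples have the same energy. Since $\omega_j\geq\omega_4>0$, infinitely many of them have the same length.
Along a sequence of distinct such tuples we may assume that each index is constant or tends to infinity,
and at least one index tends to infinity. But $\omega_j<1$ and $\omega_j\to1$. So the energies converge to a
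limit that is strictly larger than each of them, a contradiction.

We next show that $\zeta_0\in\cS$. Here we identify $\cF_\perp$ with the subspace of $\cF$ in which the modes
$j\leq3$ are empty. For a symmetric Hilbert--Schmidt kernel $Z$ of operator norm less than one, let
$\zeta(Z)=\exp(\frac12\iint Z(x,x')b_x^*b_{x'}^*)\Omega$. One has
\[
\|\vartheta^{N/2}\zeta(Z)\|^2=\det(1-\vartheta^2Z^*Z)^{-1/2}\qquad\text{if }\vartheta\geq1,\
\vartheta\norm{Z}<1 .
\]
Thus $Z\mapsto\zeta(Z)$ is locally bounded with values in each space $\dom N^\ell$. It is a polynomial in each
sector, and therefore holomorphic. Now $\zeta_0=\zeta(z(K_\perp))$, where
$K_\perp=K-\sum_{j\leq3}\proj{w_j}$ has norm $\kappa_4<1$. Translating $\zeta_0$ by $y$ replaces $K_\perp$ by
\[
K_{\fP(\cdot-y)}-\sum_{j\leq3}\proj{w_j(\cdot-y)} .
\]
By Lemma \ref{lem:K} this is a smooth function of $y$ in the Hilbert--Schmidt class. The function $z$ is
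analytic in the unit disc and $z(0)=0$. Hence the translate of $\zeta_0$ depends smoothly on $y$ in
$\cF^\infty$, which means that $\zeta_0\in\cS$. Since $w_j\in H^\infty$, the operators $d_j^*$ preserve $\cS$.
So $E_\lambda\subset\cS_\perp:=\cS\cap\cF_\perp$.

Let $\chi$ be the projection onto $\{w_1,w_2,w_3\}^\perp$. The operator $-i\partial_j$ differs from
$\chi(-i\partial_j)\chi$ by an operator of finite rank. Accordingly $P_{f,j}=P_j^\perp+A_j$, where $P_j^\perp$
acts on $\cF_\perp$ only and $A_j$ is a finite sum of terms $b^*(g)b(g')$. Each of $g,g'$ lies in $H^\infty$
and belongs either to the kernel or to the range of $\chi$. In the first case the corresponding creation and
annihilation operators preserve the Schwartz space $\mathscr S(\R^3)$ in the variable $p$. In the second case
they preserve $\cS_\perp$. The operator $P_j^\perp=P_{f,j}-A_j$ preserves $\cS_\perp$ as well. It follows that
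the algebraic tensor product $\mathscr S(\R^3)\otimes\cS_\perp$ lies in the domains of $N$ and $P_{f,j}$ and is
invariant under them. It is therefore contained in $\cS$. In particular $\mathscr S_\lambda\subset\cS$, and the
inclusion is continuous by the closed graph theorem.

Finally, the number operator of the modes $j\leq3$ is a harmonic oscillator in $p$, and its powers define the
topology of $\mathscr S_\lambda$. It commutes with $\Pi_\lambda$ and $N$ and is bounded by $N$. Hence
$\Pi_\lambda:\cS\to\mathscr S_\lambda$ is continuous.
\end{proof}

\end{document}
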